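# Equilibrium Selection in Discrete Games without Distributional Assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that in finite games of complete information, choice data jointly identify the strategic effects, the distribution of the payoff shocks, and the rule that turns payoffs into play. Earlier methods recover this rule after parameterizing the shocks, or recover the shocks after restricting play to pure equilibria. We need neither restriction. Play may be mixed, correlated or out of equilibrium, and strategic effects may have any signs. We require that play depend only on payoffs, respect two rounds of dominance, and ignore the payoffs of dominated actions. The last condition is automatic in $2\times2$ games. If payoff shifters have full support, the result holds for every distribution of shocks. With bounded shifters, the strategic effects and the rule of play remain identified for all analytic densities and for generic densities. The argument matches entire choice probability functions across outcomes. We also give a consistent estimator.

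**JEL Classification**: C14, C35, C57

## 1 Introduction

Take a game of complete information in which player $i\in\{1,\dots,N\}$ chooses an action $k\in\{0,1,\dots,m_i\}$. Payoffs and the observed action profile $Y$ obey

$$\pi_i(k,a_{-i})=U_{ik}-\theta_{ik}(a_{-i}),\qquad U_{ik}=Z_{ik}-\varepsilon_{ik}\quad(k\ge1), \tag{1.1}$$

$$\Pr\{Y=a\mid Z,\varepsilon\}=s_a(U). \tag{1.2}$$

The observed shifters $Z$ and the unobserved shocks $\varepsilon$ are independent vectors in $\mathbb R^d$, where $d=\sum_i m_i$. We normalize $U_{i0}=\theta_{i0}=0$ and $\theta_{ik}(0,\dots,0)=0$, so that intercepts belong to $\varepsilon$. There are three unknowns: the strategic effects $\theta$, the distribution $F$ of $\varepsilon$, and the *rule of play* $s$. The rule combines the solution concept with the mechanism that selects among solutions. Other covariates are conditioned on, and may affect all three unknowns arbitrarily.

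This paper asks whether the three can be told apart. Two firms that are seldom seen in the same market may hurt each other's profits, have negatively correlated shocks, or succeed in coordinating their entry. These explanations imply different counterfactuals. The data, however, reveal only the convolution of $s$ with $F$, and both factors are unknown.

The literature following Bresnahan and Reiss (1991) has answered parts of this question. Tamer (2003) identifies payoffs by sending a rival's shifter to infinity, and Kline (2015) does so under rationalizability with nonparametric shocks. This device isolates one player at a time, so it does not reveal how the shocks of different players are related. In entry games restricted to pure equilibria, some outcome is uniquely predicted and its probability traces out $F$. Kline (2016), Fox and Lazzati (2017) and Dunker et al. (2018) build on that fact, which fails once players may mix. Bjorn and Vuong (1984) and Bajari, Hong and Ryan (2010) recover selection probabilities with a parametric or known distribution of shocks. (The latter also allow a separate shock for each action profile, which (1.1) does not.) Other work leaves selection unrestricted and obtains bounds; see Ciliberto and Tamer (2009), Beresteanu, Molchanov and Molinari (2011), Li (2026), and Botosaru, Loh and Muris (2026).

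The closest paper is Kashaev and Salcedo (2021), from whom we take restriction (1.2) and the goal of discerning solution concepts. They pin down $F$ within a parametric family and then recover behavior by a completeness argument. To our knowledge it has been open whether $s$ and $F$ can be separated when both are nonparametric, even in the two-firm entry game with full-support shifters. We prove that they can, for any number of players and actions.

Our method comes from the treatment effects literature. Vytlacil and Yildiz (2007) remove an unknown error distribution by finding covariate values that offset a change in treatment. Chen, Khan and Tang (2022) locate such values by differentiating in the instrument and matching *entire distributions* across treatment arms, which frees them from monotonicity and allows vector indices. We let action profiles play the role of treatment arms. When players mix, no single covariate value need deliver a match, so we match weighted combinations of values. The means of the weights reveal $\theta$, and the weights in their entirety reveal $s$ and $F$.

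Section 2 proves the main theorem and Section 3 applies it. Section 4 treats bounded shifters and an alternative behavioral condition. Section 5 covers estimation.

## 2 Identification

By independence and (1.2), the choice probabilities are

$$P_a(z)\equiv\Pr\{Y=a\mid Z=z\}=\int s_a(z-e)\,dF(e)=(s_a*F)(z).$$

For $k\ge1$ let $e_{ik}$ be the unit vector of coordinate $(i,k)$, and let $e_{i0}=-\sum_{k\ge1}e_{ik}$. Moving along $e_{ik}$ makes action $k$ more attractive relative to all other actions of player $i$. Write $\partial_{ik}$ for the derivative in that direction, and define

$$D_a=\prod_i\prod_{k\ne a_i}(-\partial_{ik}),\qquad g_a=D_aP_a,\qquad \mu_a=D_as_a .$$

Then $g_a$ is identified, and

$$g_a=\mu_a*F. \tag{2.1}$$

Derivatives are taken in the sense of generalized functions (Schwartz distributions), so no smoothness is assumed. We use two standard facts (Hörmander 1990, Chapters 4 and 7). First, convolution is commutative and associative when all factors but one have compact support. Second, the Fourier transform $\varphi_\mu$ of a compactly supported $\mu$ is entire. Such a $\mu$ is therefore zero if all its moments vanish, or if $\varphi_\mu$ vanishes on a nonempty open subset of $\mathbb R^d$.

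Without strategic effects, each $\mu_a$ is the unit mass $\delta_0$, and (2.1) is the usual formula for the error density in a random utility model. Next take two players with binary actions, where the first ignores the second and has effect $\gamma$ on her. This is a triangular treatment model, with $\mu_{00}=\delta_{(0,0)}$ and $\mu_{10}=\delta_{(0,\gamma)}$. Hence

$$g_{10}(z_1,z_2)=g_{00}(z_1,z_2-\gamma),$$

which is a differentiated form of the matching condition in Chen, Khan and Tang (2022).

In a general game the weights $\mu_a$ are spread out and unknown. Let $0$ denote the profile $(0,\dots,0)$. We say that candidate weights $\tilde\mu_a$ *match* if

$$\tilde\mu_0*g_a=\tilde\mu_a*g_0\quad\text{for every profile }a. \tag{2.2}$$

The true weights match by (2.1), and $F$ does not appear in (2.2). The same equation is the "cross relation" of blind channel identification (Xu et al. 1995), where uniqueness is obtained by assuming that the channels have no common zeros. We will derive uniqueness from the players' rationality instead.

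Call action $k$ of player $i$ *dominated* at $U=u$ if another pure action pays strictly more against every $a_{-i}$. Let $O_{ik}$ be the open set of such $u$. Our conditions follow, with statements about $s$ required only almost everywhere.

ASSUMPTION A-1: $Z$ and $\varepsilon$ are independent. $Z$ has a density, which is positive almost everywhere on an open set $\mathcal Z$.

ASSUMPTION A-2: Equation (1.2) holds for a measurable $s$ whose values are probability distributions on action profiles.

ASSUMPTION A-3: (i) Dominated actions are not played. (ii) If every rival of $i$ has only one undominated action, then $i$ plays a best response to those actions.

ASSUMPTION A-4: For every $i$, $k$ and $t>0$, $s(u-te_{ik})=s(u)$ on $O_{ik}$.

Assumption A-1 does not restrict $F$, which need have no density and no moments. Assumption A-2 allows players to use sunspots and private randomization. Assumption A-3 is implied by level-2 rationality (Aradillas-López and Tamer 2008), and hence by rationalizability and by Nash or correlated equilibrium. Assumption A-4 says that making a dominated action still worse does not change play. In $2\times2$ games it follows from A-3.

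Call $(\theta,s)$ *admissible* if it satisfies A-2 to A-4. For a coordinate $c=(i,k)$ with $k\ge1$, put

$$I_c=\Big[\min_{a_{-i}}\theta_c(a_{-i}),\ \max_{a_{-i}}\theta_c(a_{-i})\Big],\qquad R=\prod_cI_c .$$

Let $\mu$ have compact support, and let $\alpha$ be a multi-index for the coordinates other than $c$. The *partial moment* $\mu^{c,\alpha}$ is the generalized function on $\mathbb R$ given by

$$\langle\mu^{c,\alpha},\psi\rangle=\langle\mu,\ \psi(u_c)\,u_{-c}^{\alpha}\rangle .$$

In particular, $\mu^{c,0}$ is the marginal of $\mu$ on coordinate $c$. The binomial theorem gives

$$(\mu*\nu)^{c,\alpha}=\sum_{\beta\le\alpha}\binom{\alpha}{\beta}\,\mu^{c,\alpha-\beta}*\nu^{c,\beta}. \tag{2.3}$$

The first lemma translates the behavioral assumptions into properties of the weights.

**Lemma 2.1.** *Let $(\theta,s)$ be admissible and let $c=(i,k)$ be a coordinate.*

*(i) Every $\mu_a$ is supported in $R$.*

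*(ii) If $a_i=0$, then $\mu_a^{c,0}$ is the unit mass at $\theta_c(a_{-i})$.*

*(iii) Every $\mu_0^{c,\alpha}$ is the derivative of a bounded function.*

*(iv) Two admissible pairs with the same $\mu_a$ have the same $s_a$ almost everywhere.*

*Proof.* (i) If $u_c$ lies below $I_c$, action $0$ dominates $k$. If it lies above, $k$ dominates $0$. The sets $O_{jl}$ therefore cover the complement of $R$. If $l=a_j$, then $s_a=0$ on $O_{jl}$ by A-3(i). If $l\neq a_j$, then $\partial_{jl}$ is a factor of $D_a$, and $\partial_{jl}s_a=0$ on $O_{jl}$ by A-4. In both cases $\mu_a=0$ on $O_{jl}$.

For the remaining parts, fix $a$ and use the coordinates

$$x_{jl}=u_{jl}-u_{j,a_j},\qquad l\ne a_j, \tag{2.4}$$

where $u_{j0}=0$. This linear change of variables preserves volume and turns $\partial_{jl}$ into $\partial/\partial x_{jl}$ for $l\neq a_j$. Take $M>2\max|\theta|$. Then $R$ lies inside the open cube $\{\max|x_{jl}|<M\}$. Moreover, $l$ dominates $a_j$ when $x_{jl}\ge M$, and $a_j$ dominates $l$ when $x_{jl}\le-M$. Let $\chi$ be a smooth, compactly supported function on $\mathbb R$ that equals one on $[-M,M]$.

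(ii) Since $a_i=0$, we have $x_c=u_c$. For a test function $\psi$, part (i) and integration by parts give

$$\langle\mu_a^{c,0},\psi\rangle=\int s_a\,\psi'(x_c)\prod_{(j,l)\ne c}\chi'(x_{jl})\,dx .$$

The product vanishes unless $|x_{jl}|\ge M$ for all $(j,l)\ne c$. If one of these coordinates is at least $M$, then $s_a=0$. If all are at most $-M$, the rivals play $a_{-i}$ and player $i$ chooses between $0$ and $k$, so A-3 gives $s_a=1\{x_c<\theta_c(a_{-i})\}$. Since $\chi'$ integrates to one over $(-\infty,-M]$, the integral equals $\psi(\theta_c(a_{-i}))$.

(iii) For $a=0$ we have $x=u$. Let $q(u_{-c})$ be the result of differentiating $u_{-c}^\alpha\prod_{b\ne c}\chi(u_b)$ once in each of its variables. Then

$$\langle\mu_0^{c,\alpha},\psi\rangle=\int\psi'(u_c)\Big[\int s_0(u)\,q(u_{-c})\,du_{-c}\Big]du_c ,$$

and the bracket is bounded by $\int|q|$.

(iv) Choose $M$ large enough for both pairs. The difference between the two versions of $s_a$ is annihilated by $D_a$, and vanishes when some $x_{jl}$ exceeds $M$. Its convolution with a smooth compactly supported kernel has the same two properties, for a larger $M$. Integrating from $+\infty$ in one coordinate after another shows that this convolution is zero. As the kernel is arbitrary, the difference is zero. ∎

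The next lemma is the central step. A discrepancy between two sets of matching weights must reappear at every action profile, shifted by the strategic effect. The box $R$ is too narrow to contain all of these shifted copies.

**Lemma 2.2.** *Let $(\theta,s)$ and $(\tilde\theta,\tilde s)$ be admissible, and suppose that*

$$\tilde\mu_0*\mu_a=\tilde\mu_a*\mu_0\quad\text{for all }a. \tag{2.5}$$

*Then $\tilde\theta=\theta$, and $\tilde s=s$ almost everywhere.*

*Proof.* Take $c=(i,k)$ and a profile with $a_i=0$. By (2.3), Lemma 2.1(ii) and the normalization of $\theta$, the $c$-marginal of the left side of (2.5) is the unit mass at $\theta_c(a_{-i})$. That of the right side is the unit mass at $\tilde\theta_c(a_{-i})$. Hence $\tilde\theta=\theta$, and the two pairs share the box $R$.

Put $\nu_a=\tilde\mu_a-\mu_a$. Each $\nu_a$ is supported in $R$, and (2.5) becomes

$$\mu_0*\nu_a=\mu_a*\nu_0 . \tag{2.6}$$

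Suppose $\nu_0\ne0$, and let $r$ be the lowest degree at which it has a nonzero moment. We have $r\ge1$, because $\mu_0$ and $\tilde\mu_0$ both have total mass one. Choose a monomial of degree $r$ with nonzero moment, and a coordinate $c=(i,k)$ that appears in it. Deleting the power of $u_c$ from this monomial gives a nonzero partial moment $\nu_0^{c,\beta}$ with $|\beta|<r$.

Now let $\alpha$ be a multi-index of lowest degree such that $\nu_a^{c,\alpha}\ne0$ for some profile with $a_i=0$. Then $|\alpha|<r$. Apply (2.3) to (2.6) for any profile with $a_i=0$. By the choice of $\alpha$, only one term survives on each side:

$$\mu_0^{c,0}*\nu_a^{c,\alpha}=\mu_a^{c,0}*\nu_0^{c,\alpha}.$$

Write $\zeta=\nu_0^{c,\alpha}$. By Lemma 2.1(ii),

$$\nu_a^{c,\alpha}=\zeta\big(\cdot-\theta_c(a_{-i})\big)\quad\text{whenever }a_i=0. \tag{2.7}$$

In particular, $\zeta\neq0$.

The left side of (2.7) is supported in $I_c$. Choosing $a_{-i}$ to maximize $\theta_c$ shows that $\zeta$ is supported in $(-\infty,0]$. Choosing it to minimize $\theta_c$ shows that $\zeta$ is supported in $[0,\infty)$. So $\zeta$ is supported at the origin.

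By Lemma 2.1(iii), $\zeta$ is the derivative of a bounded function, which must then be constant on each side of the origin. Hence $\zeta=\kappa\delta_0$ for some number $\kappa$. But

$$\kappa=\langle\zeta,1\rangle=\langle\nu_0,u_{-c}^\alpha\rangle=0,$$

because $|\alpha|<r$. This contradicts $\zeta\ne0$.

Therefore $\nu_0=0$, and (2.6) gives $\varphi_{\mu_0}\varphi_{\nu_a}=0$ for every profile $a$. Since $\varphi_{\mu_0}(0)=1$, the transform $\varphi_{\nu_a}$ vanishes near the origin, so $\nu_a=0$. Lemma 2.1(iv) completes the proof. ∎

**Theorem 2.1.** *Let Assumptions A-1 to A-4 hold with $\mathcal Z=\mathbb R^d$. Then the distribution of $(Y,Z)$ determines $\theta$ and $F$, and determines $s$ almost everywhere.*

*Proof.* Let $(\tilde\theta,\tilde s,\tilde F)$ satisfy the assumptions and generate the same data. Then

$$\mu_a*F=g_a=\tilde\mu_a*\tilde F\quad\text{on }\mathcal Z,\ \text{ for all }a. \tag{2.8}$$

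The second equality implies that the weights $\tilde\mu_a$ satisfy (2.2). Substituting the first equality into (2.2) gives

$$\tau_a*F=0,\qquad\text{where }\tau_a=\tilde\mu_0*\mu_a-\tilde\mu_a*\mu_0 . \tag{2.9}$$

Thus $\varphi_{\tau_a}\varphi_F=0$. A characteristic function is nonzero near the origin, and $\tau_a$ has compact support, so $\tau_a=0$. Lemma 2.2 yields $\tilde\theta=\theta$ and $\tilde s=s$.

Equation (2.8) now gives $\varphi_{\mu_0}(\varphi_F-\varphi_{\tilde F})=0$. The first factor is nonzero on a dense set and the second is continuous. Hence $\tilde F=F$. ∎

The theorem recovers the distribution of play in almost every realized game, although the researcher never observes which game was played. The population distribution therefore decides whether play is a pure Nash equilibrium, a possibly mixed Nash equilibrium, a correlated equilibrium, or none of these. Under Nash play, $s(u)$ is a mixture of the outcome distributions of the equilibria of a known game. The selection probabilities are then identified wherever those distributions are linearly independent.

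## 3 Examples

The first three examples show what the theorem delivers. The fourth shows that A-2 and A-3(ii) cannot be dropped. In $2\times2$ games we write $u_i$ for $u_{i1}$ and $\gamma_i$ for $\theta_{i1}(1)$.

**Example 1. (Entry with mixed or coordinated play)** Let $\gamma_1,\gamma_2>0$. Outside $R=[0,\gamma_1]\times[0,\gamma_2]$, dominance determines the outcome. Inside $R$ our assumptions leave $s$ completely free. The weights for no entry and for duopoly are

$$\mu_{00}=\delta_0+\partial_1\partial_2(s_{00}1_R),\qquad \mu_{11}=\delta_\gamma+\partial_1\partial_2(s_{11}1_R).$$

Under pure equilibria the second terms vanish and $g_{00}=F$. Otherwise $g_{00}$ is a distorted version of $F$, and a researcher who assumes pure strategies will mistake miscoordination for dependence between the shocks. Theorem 2.1 separates the two under rationalizability and (1.2) alone.

In the mixed equilibrium the firms enter with probabilities $p_1=u_2/\gamma_2$ and $p_2=u_1/\gamma_1$. If play is Nash, this equilibrium is selected with probability

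$$\lambda(u)=\frac{s_{11}(u)}{p_1p_2},$$

and the equilibrium $(1,0)$ with probability $s_{10}(u)-\lambda(u)p_1(1-p_2)$. Both are identified.

**Example 2. (No pure equilibrium)** Let $\gamma_1>0>\gamma_2$, as in an inspection game. In the interior of $R=[0,\gamma_1]\times[\gamma_2,0]$, the only equilibrium is completely mixed, so methods based on pure equilibria are unavailable. The theorem needs no prior knowledge of the signs. It also determines whether the players actually mix with the Nash probabilities.

**Example 3. (Product choice with many firms)** Let each firm stay out or choose one of several product types, as in Mazzeo (2002). The effects $\theta_{ik}(a_{-i})$ may depend arbitrarily on which rivals offer which types. Suppose a Nash equilibrium is drawn with probabilities that depend on whether it is mixed, whether it is Pareto dominated by another equilibrium, and whether it has the highest joint profit among equilibria. Bajari, Hong and Ryan (2010) use rules of this kind.

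Making a dominated action worse changes neither the set of equilibria nor any payoff difference between them. Hence A-4 holds, and the theorem applies without the researcher knowing that the rule has this form.

**Example 4. (Two failures of identification)** Return to Example 1. Let $F$ have a positive continuous density $f$, and let $s_a=1/4$ on $R$ for all $a$. Put $\tilde f=f+t\,\partial_1\partial_2\psi$ for a nonzero test function $\psi$. For small $t>0$ this is another positive density. The functions $b_a=s_a*(f-\tilde f)=\pm t\,\mu_a*\psi$ are uniformly $O(t)$, vanish outside a fixed compact set, and sum to zero. Under $\tilde f$, let outcome $a$ be played on $\{U\in R\}$ with probability

$$\frac14+\frac{b_a(Z)}{(1_R*\tilde f)(Z)} .$$

For small $t$ these are valid probabilities, and they reproduce every $P_a$. So $F$ is not identified if play may depend on $Z$ given payoffs.

Next let $\varepsilon=\tilde\varepsilon+\eta$, where $\eta\in[0,1]^2$ is nondegenerate and independent of $\tilde\varepsilon$. The rule $\tilde s(u)=E[s(u-\eta)]$, combined with the shocks $\tilde\varepsilon$, generates the same data. It satisfies A-2, A-3(i) and A-4 for the effects $\tilde\gamma_i=\gamma_i+1$. So without A-3(ii), none of the three unknowns is identified.

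## 4 Extension

### 4.1 Bounded shifters

Because the weights have compact support, the matching condition (2.2) is local. It can therefore be used without observing extreme values of $Z$.

ASSUMPTION A-5: $R$ lies in a known compact box $\mathcal B$, and $\mathcal A-\mathcal B\subset\mathcal Z$ for a nonempty open set $\mathcal A$.

ASSUMPTION A-6: If a generalized function $\tau$ is supported in $\mathcal B+\mathcal B$ and $\tau*F=0$ on $\mathcal A$, then $\tau=0$.

Assumption A-5 asks the shifters to vary by more than the strategic effects can. In Example 1 with $0\le\gamma_i\le B$, it suffices that $\mathcal Z$ contain a square of side greater than $B$. Assumption A-6 is a completeness condition. It is imposed only on the true $F$, and competing distributions remain unrestricted. Genericity of completeness is familiar from other settings; see Andrews (2017).

**Theorem 4.1.** *(i) Under Assumptions A-1 to A-6, $\theta$ and $s$ are identified among all structures that satisfy A-1 to A-5.*

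*(ii) Assumption A-6 holds whenever $F$ has a real-analytic density on $\mathbb R^d$.*

*(iii) The densities that satisfy A-6 contain a dense $G_\delta$ subset of the space of all probability densities with the $L^1$ metric.*

*Proof.* (i) The weights $\tilde\mu_a$ of a competing structure are supported in $\mathcal B$. The restriction of $\tilde\mu_a*g$ to $\mathcal A$ thus depends only on the restriction of $g$ to $\mathcal Z$. So (2.8) implies that (2.9) holds on $\mathcal A$. Assumption A-6 gives $\tau_a=0$, and Lemma 2.2 applies.

(ii) The convolution of a compactly supported $\tau$ with a real-analytic function is real-analytic. If it vanishes on $\mathcal A$, it vanishes everywhere. Then $\tau=0$, as in the proof of Theorem 2.1.

(iii) For an integer $r\ge1$, let $T_r$ be the set of $\tau$ supported in $\mathcal B+\mathcal B$ such that

- $|\langle\tau,\psi\rangle|\le r\|\psi\|_{C^r}$ for every test function $\psi$, and
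- some moment of $\tau$ of degree at most $r$ has absolute value at least $1/r$.

Every nonzero $\tau$ supported in $\mathcal B+\mathcal B$ lies in some $T_r$. By the Banach–Alaoglu theorem, each $T_r$ is sequentially compact for convergence against test functions. Let $E_r$ be the set of densities $f$ such that $\tau*f=0$ on $\mathcal A$ for some $\tau\in T_r$.

Suppose $f_n\in E_r$ and $f_n\to f$ in $L^1$. Along a subsequence, the associated $\tau_n$ converge to some $\tau\in T_r$. For a test function $\psi$ supported in $\mathcal A$,

$$0=\int\langle\tau_n,\psi(\cdot+e)\rangle f_n(e)\,de\ \longrightarrow\ \langle\tau*f,\psi\rangle ,$$

because the brackets in the integral are uniformly bounded and converge pointwise. So $E_r$ is closed.

Convolutions with normal densities are real-analytic and dense, and by (ii) none of them lies in $E_r$. Each $E_r$ is thus nowhere dense, and Baire's theorem gives the claim. ∎

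Part (ii) covers every shock vector that contains an independent, nondegenerate normal component, however small.

A condition like A-5 is needed even when the true shocks are normal. In Example 1, let a fair coin select between the two pure equilibria, and let $Z_1\in(0,L)$ almost surely with $L<\gamma_1$. For any $t>0$, replace $\gamma_1$ by $\gamma_1+t$ and $\varepsilon_1$ by $\varepsilon_1-t\,1\{\varepsilon_1<L-\gamma_1\}$. No best response changes, so the data are the same.

### 4.2 Rules that respond to dominated payoffs

Beyond $2\times2$ games, A-4 is a restriction on behavior. It can be traded for a regularity condition.

ASSUMPTION A-4′: Every $\mu_a$ is a finite signed measure.

With binary actions this holds, for instance, if each $s_a$ is a finite linear combination of products of bounded monotone functions of single coordinates. The weights may now have unbounded support, so we replace the moment argument with one of Wiener–Hopf type.

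**Theorem 4.2.** *Let A-1 to A-3 and A-4′ hold with $\mathcal Z=\mathbb R^d$, and let $\varphi_F$ be nonzero on a dense set. Then $(\theta,s,F)$ is identified among all structures that satisfy A-1 to A-3 and A-4′.*

*Proof.* In the coordinates (2.4), A-3(i) implies that $s_a$ and $\mu_a$ are supported in the orthant $\{x\le M\}$. The argument for Lemma 2.1(iv) then gives $s_a(x)=\mu_a\{y:y>x\}$ almost everywhere, with inequalities taken componentwise. Send all coordinates but one to $-\infty$ and apply A-3. For $c=(i,k)$ and $a_i\in\{0,k\}$, this shows that the $u_c$-marginal of $\mu_a$ is the unit mass at $\theta_c(a_{-i})$.

An observationally equivalent structure has $\varphi_{\mu_a}\varphi_F=\varphi_{\tilde\mu_a}\varphi_{\tilde F}$ for all $a$. Hence $(\varphi_{\mu_a}\varphi_{\tilde\mu_b}-\varphi_{\mu_b}\varphi_{\tilde\mu_a})\varphi_F=0$, and by continuity

$$\mu_a*\tilde\mu_b=\mu_b*\tilde\mu_a\quad\text{for all }a,b. \tag{4.1}$$

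Taking marginals gives $\tilde\theta=\theta$, as before.

Fix $c=(i,k)$. Let $a$ have $a_i=0$, with $a_{-i}$ maximizing $\theta_c$. Let $b$ have $b_i=k$, with $b_{-i}$ minimizing $\theta_c$. For $t\in\mathbb R^{d-1}$, let $\rho_{a,t}$ be the $u_c$-marginal of the complex measure $\exp(\sqrt{-1}\,t\cdot u_{-c})\,\mu_a$, translated by $-\theta_c(a_{-i})$. Define $\rho_{b,t}$, $\tilde\rho_{a,t}$ and $\tilde\rho_{b,t}$ in the same way.

By A-3(i), the two measures indexed by $a$ are supported in $(-\infty,0]$, and the two indexed by $b$ in $[0,\infty)$. By dominated convergence, all four tend to $\delta_0$ in total variation as $t\to0$. For small $t$, the Neumann series thus gives each a convolution inverse supported in the same half-line. Equation (4.1) yields

$$\tilde\rho_{a,t}*\rho_{a,t}^{-1}=\tilde\rho_{b,t}*\rho_{b,t}^{-1}.$$

The two sides are supported in opposite half-lines, so both are a multiple of $\delta_0$. Near the origin, therefore, the ratio $\varphi_F/\varphi_{\tilde F}=\varphi_{\tilde\mu_a}/\varphi_{\mu_a}$ does not depend on its $c$-th argument. This holds for every $c$, so the ratio equals one near the origin. It follows that $\varphi_{\tilde\mu_a}=\varphi_{\mu_a}$ near the origin for every profile $a$.

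Finally, take any finite measure supported in $\{x\le M\}$. In each variable separately, its Fourier transform is the continuous boundary value of a function holomorphic in a half-plane. If the transform vanishes on an open cube, the reflection principle, applied one variable at a time, shows that it vanishes everywhere. This gives $\tilde\mu_a=\mu_a$, and hence $\tilde s=s$. It also shows that $\varphi_{\mu_0}$ is nonzero on a dense set, so $\tilde F=F$. ∎

## 5 Estimation

Suppose we observe $(Y,Z)$ in $n$ independent, identically distributed markets. Fix a positive, continuous, integrable weight $w$ on $\mathbb R^d$. Let $\hat P_a$ be first-stage estimators with values in $[0,1]$ such that

$$\xi_n\equiv\sum_a\int_{\mathcal Z}|\hat P_a-P_a|\,w\,dz\ \overset{p}{\to}\ 0 .$$

Nearest-neighbor regression with $k_n$ neighbors qualifies if $k_n\to\infty$ and $k_n/n\to0$. Stone (1977) shows that it is consistent in $L^1$ of the distribution of $Z$, without smoothness conditions. This carries over to $\xi_n$, because the integrand is bounded and $w\,dz$ on $\mathcal Z$ is absolutely continuous with respect to that distribution.

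Let $(\hat\theta,\hat s,\hat F)$ be a measurable choice that comes within $1/n$ of the infimum of

$$\sum_a\int_{\mathcal Z}|\hat P_a-\tilde s_a*\tilde F|\,w\,dz .$$

The infimum runs over all probability distributions $\tilde F$ and all admissible $(\tilde\theta,\tilde s)$ whose box lies in $\mathcal B$. This second stage needs no smoothing parameter or penalty.

**Theorem 5.1.** *Under Assumptions A-1 to A-6, $\hat\theta\overset{p}{\to}\theta$, and $\int\hat s_a\psi\overset{p}{\to}\int s_a\psi$ for every profile $a$ and every integrable $\psi$. If $\mathcal Z=\mathbb R^d$, then A-6 may be omitted, and in addition $\hat F$ converges weakly to $F$ in probability.*

*Proof.* By the triangle inequality, the fitted probabilities lie within $2\xi_n+1/n$ of the true ones in the weighted $L^1$ distance. It thus suffices to prove convergence for any deterministic feasible sequence $(\theta_n,s_n,F_n)$ with $s_{n,a}*F_n\to P_a$ in that distance.

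Every subsequence has a further subsequence along which $\theta_n\to\tilde\theta$, $s_n\to\tilde s$ in the weak-star topology of $L^\infty$, and $F_n\to\tilde F$ vaguely. Here $\tilde F$ is a measure of mass at most one.

The pair $(\tilde\theta,\tilde s)$ is admissible. Indeed, nonnegativity and adding up survive weak-star limits. Apart from a null set of ties, A-3 and A-4 are linear equations on open sets defined by strict payoff inequalities. A compact subset of such a set for $\tilde\theta$ lies in the corresponding set for $\theta_n$ when $n$ is large, so these equations also pass to the limit.

For a test function $\psi$ supported in $\mathcal Z$, the functions $e\mapsto\langle\mu_{n,a},\psi(\cdot+e)\rangle$ have a common compact support and a common Lipschitz constant. They converge pointwise, and hence uniformly. Integrating them against $F_n$ shows that $\mu_{n,a}*F_n\to\tilde\mu_a*\tilde F$ on $\mathcal Z$. The same sequence converges to $g_a$, so (2.8) holds.

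The proofs of Theorems 2.1 and 4.1(i) use (2.8), but not the total mass of $\tilde F$. They give $(\tilde\theta,\tilde s)=(\theta,s)$, and $\tilde F=F$ under full support. Vague convergence to a probability distribution is weak convergence. Since every subsequence leads to the same limit, the theorem follows. ∎

## 6 Concluding Remarks

Dependence between payoff shocks can be distinguished from coordination between players without a parametric model of either. Matching across outcomes removes the distribution of the shocks, and two rounds of dominance make the match unique. For $2\times2$ games with full-support shifters, this settles the question for every rationalizable rule that depends only on payoffs, and for every distribution of shocks.

For larger games we have needed A-4 or A-4′, and we do not know whether both can be dropped. Our argument also takes the strategic effects to be nonrandom given covariates, so it does not cover a separate shock for each action profile. Finally, we have established consistency only. Recovering $s$ involves deconvolution, and convergence rates, computation and finite-sample performance remain to be studied.
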